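\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.3cm,vmargin=2.3cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\UU}{\mathcal U}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\db}{\bar\partial}
\newcommand{\Db}{\bar D}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sv}{\mathbf s}

\begin{document}
\title[Well-posedness through singularities for LLG]{Well-posedness through finite-time singularities for the Landau-Lifshitz-Gilbert equation in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

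\begin{abstract}
We study the Landau-Lifshitz-Gilbert equation from $\R^2$ into $S^2$,
\[
u_t=a(\Delta u+|\nabla u|^2u)-b\,u\wedge\Delta u,\qquad a^2+b^2=1,\quad a>0,
\]
beyond its blow-up time, with no symmetry or smallness assumption. Take any solution that blows up with one bubble at each singular point and with at most polynomial growth of the gradient. We prove that the nearby data whose solutions stay smooth past the blow-up time form an open dense set, and that the solution map extends \emph{continuously} from this set to a full neighborhood. The equation therefore selects its own continuation, and this is not the usual weak solution with non-increasing energy. Every bubble shrinks at a rate $|t-T|^{k+o(1)}$ with $k$ a positive integer, and comes back at the same rate, rotated by $k\pi$. The result covers the harmonic map flow. It also applies to the multi-point blow-up solutions of Wei, Zhang and Zhou, and shows that they are unstable.
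\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
The Landau-Lifshitz-Gilbert equation (LLG) for a planar ferromagnet is
\begin{equation}\label{LLG}
\begin{cases}
u_t=a(\Delta u+|\nabla u|^2u)-b\,u\wedge\Delta u&\text{in }\R^2\times(0,T),\\
u(\cdot,0)=u_0\in S^2&\text{in }\R^2,
\end{cases}
\end{equation}
where $a^2+b^2=1$ and $a>0$. The case $b=0$ is the harmonic map flow (HMF). The energy $\frac12\int|\nabla u|^2$ is scale invariant, and a harmonic map of degree one has energy $4\pi$. By Struwe \cite{Struwe} for HMF, and by Guo-Hong \cite{GuoHong} and Harpes \cite{Harpes} for LLG, smoothness is lost only when harmonic spheres bubble off. Discarding the bubbles and restarting gives a global weak solution with non-increasing energy, which we call the \emph{Struwe solution}.

Blow-up does occur. For HMF it was found by Chang-Ding-Ye \cite{CDY}. The quantized rates predicted in \cite{BHK} were realized in the corotational class by Rapha\"el-Schweyer \cite{RS1,RS2}, and D\'avila-del Pino-Wei \cite{DPW} constructed blow-up without symmetry. For LLG, equivariant examples are due to Xu-Zhao \cite{XZ}. Wei-Zhang-Zhou \cite{WZZ} constructed solutions that blow up at any $N$ prescribed points, and left their stability open. For the structure of the map at the singular time, see Song-Waldron \cite{SW}, He-Li-Song \cite{HLS} and Rupflin-Waldron-Woodward \cite{RWW}.

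What happens after blow-up is less clear. Topping \cite{Top02} and Bertsch-Dal Passo-van der Hout \cite{BDH} showed that a weak solution of HMF may reattach a bubble, so continuations are not unique. For the solutions of \cite{DPW}, one such \emph{reverse bubbling} continuation is constructed there, together with a codimension-one manifold of data that blow up at one point. On the basis of formal asymptotics and numerics, van den Berg and Williams \cite{BW} made two predictions for LLG:
\begin{itemize}
\item blow-up is non-generic and has codimension one, also outside the equivariant class;
\item the continuation that depends continuously on the data reattaches the bubble at once, rotated by $\pi$.
\end{itemize}
Instability caused by the rotation of the bubble was also suggested in \cite{MRR,RS1}. To our knowledge, neither non-genericity nor continuous dependence has been proved without symmetry, even for HMF. We prove both for all one-bubble singularities of polynomial rate.

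\subsection{Main results}
Let $\mathcal X$ be the set of maps $u_0:\R^2\to S^2$ with $\nabla u_0\in H^3$, with the complete metric $\min\{1,\|u_0-\tilde u_0\|_{H^4}\}$. Write $T(u_0)$ for the lifespan of the classical solution. Suppose $T=T(u_0)<\infty$, with singular points $x_1,\dots,x_N$. We call the blow-up \emph{simple} if
\begin{equation}\label{simple}
|\nabla u(t)|^2dx\rightharpoonup|\nabla u(T)|^2dx+8\pi\sum_{j=1}^N\delta_{x_j}\quad\text{as }t\uparrow T,
\end{equation}
and of \emph{finite order} if, for some $K_0<\infty$,
\begin{equation}\label{finite}
\liminf_{t\uparrow T}\,(T-t)^{K_0}\|\nabla u(t)\|_{L^\infty}<\infty .
\end{equation}

\begin{theorem}\label{main}
Assume $a^2+b^2=1$ and $a>0$. Let $u_0\in\mathcal X$ lead to a simple blow-up of finite order at time $T$. There are $T_1>T$ and an open neighborhood $\UU\subset\mathcal X$ of $u_0$ with the following properties.
\begin{enumerate}
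\item[(i)] \emph{(Generic regularity.)} The set $\GG=\{\tilde u_0\in\UU: T(\tilde u_0)>T_1\}$ is open and dense in $\UU$.
\item[(ii)] \emph{(Well-posedness.)} The solution map $\GG\to C([0,T_1];L^2_{\rm loc}(\R^2))$ has a unique continuous extension $\tilde u_0\mapsto\bar u$ to $\UU$.
\item[(iii)] \emph{(Structure.)} Each $\bar u$ is a weak solution of \eqref{LLG}, smooth on $\R^2\times(0,T_1]$ except at finitely many points. At each such point $(x_*,t_*)$ there are an integer $k\ge1$, a harmonic map $W_*$ of degree $\pm1$, and parameters $\xi(t)\to x_*$ and $p(t)\in\C\setminus\{0\}$ such that, as $t\to t_*$ from either side,
\[
\bar u(\xi(t)+p(t)z,t)\to W_*(z)\ \text{ locally uniformly},\qquad |p(t)|=|t-t_*|^{k+o(1)},
\]
and $|\nabla\bar u(t)|^2dx\rightharpoonup|\nabla\bar u(t_*)|^2dx+8\pi\delta_{x_*}$ near $x_*$. If $t_*<T_1$, then
\[
\lim_{s\downarrow0}\frac{p(t_*+s)}{p(t_*-s)}=(-1)^k .
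\]
\item[(iv)] \emph{(Separation.)} Suppose that the largest of the integers $k$ at $(x_1,T),\dots,(x_N,T)$ is odd. Then $\GG\cap\UU'$ is disconnected for every sufficiently small neighborhood $\UU'$ of $u_0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
At every such $u_0$, the Struwe solution is a discontinuous function of the data, with values in $C([0,T_1];L^2_{\rm loc})$. Theorem \ref{main} applies to the solutions of \cite[Theorem 1]{WZZ}, with $k=1$ at every point. Thus these solutions are limits of solutions that stay smooth beyond $T$, and all such approximations converge to one continuation, in which each bubble returns rotated by $\pi$.
\end{corollary}

\begin{remark}\leavevmode
\begin{enumerate}
\item The blow-up set $\UU\setminus\GG$ has no interior by (i), and in case (iv) it separates. In this topological sense it has codimension exactly one. We do not prove that it is a manifold.
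\item No rate is assumed beyond \eqref{finite}. That the exponent is an integer is part of the conclusion. For even $k$ the bubble returns without rotation.
\item We do not treat several bubbles at one point, or a bubble that shrinks faster than every power of $T-t$. Generic regularity for \emph{all} data therefore remains open.
\end{enumerate}
\end{remark}

\subsection{Strategy and novelties in the proof}

\subsubsection{A reduced equation that is valid down to scale zero}
Near a singular point we compare the solution with a polynomial body map $v$. In a stereographic coordinate the difference is a pole $p/(z-\xi)$ plus a remainder. We show that
\[
\ell\,\dot p\approx2(a-ib)\,\db v
\]
in integrated form, where $\ell$ is a large logarithm. The error is uniform as $p\to0$, so it covers near misses and times after the collapse. Hence, at every scale, $p$ is close to a complex polynomial in $t$. This gives the integer rates and the factor $(-1)^k$.

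\subsubsection{A logarithmic gain for the distance between two solutions}
The $L^2$ distance between two solutions grows only through the product $|\db u|\,|\nabla u|$, rather than $|\nabla u|^2$. Once translations are removed, the only dangerous direction is the scaling and rotation mode. Its $L^2$ mass is spread over many scales, so little of it lies in the core. The distance then grows by a factor $1+o(1)$ on each dyadic time interval, which is enough for uniqueness.

\subsubsection{Steering the bubble}
The same mode does not decay under the linearized flow. This lets us add a non-real constant to the polynomial by an arbitrarily small change of the data. The new polynomial has no real zero, so that bubble does not collapse.

\subsection{Comments on related problems and techniques}
The use of $\db u$ goes back to Topping \cite{Top97}. The favorable sign in its Bochner formula was exploited by Liu-Yang \cite{LY} and Song-Waldron \cite{SW}, and for the Landau-Lifshitz flow by Li and Song (see \cite{HLS}). A logarithmic gain in the blow-up rate is obtained in \cite{HLS}. The complex parameter $p$, and sharper non-local equations for it, appear in \cite{DPW,WZZ}. Our normal form comes from the Carleman similarity principle (cf. \cite{FHS}), and our iteration is of Campanato type.

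Continuation by limits of smooth solutions was studied for the critical nonlinear Schr\"odinger equation by Merle \cite{Merle}. There the phase is lost and the limit is not unique. See Lan \cite{Lan} for a stable continuation for critical gKdV, Kim-Kwon \cite{KK} for rotational instability in the Chern-Simons-Schr\"odinger equation, and Bamler-Kleiner \cite{BK} for well-posedness of the Ricci flow through singularities.

\subsection{Main steps of the proof}
Section \ref{s2} puts all nearby solutions in a common one-bubble form. Section \ref{s3} proves the reduced equation at one scale, and Section \ref{s4} iterates it. Section \ref{s5} contains the upper and lower bounds for perturbations. Theorem \ref{main} is proved in Section \ref{s6}.

\section{Notations and preliminaries}\label{s2}

\begin{itemize}
\item We identify $\R^2$ with $\C$. The ball $B_r$ is centered at $0$, $\|\cdot\|_r$ is the spatial $L^r$ norm, and $\mathcal C$ is the Cauchy transform, so that $\db\mathcal Cf=f$. The norm $\|\cdot\|$ of a polynomial is the sum of the moduli of its coefficients.
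\item We set $\mu=a-ib$, $\nu=2+a/2$, $\gamma=1-2/\nu$, and $\sigma(w)=(2w,1-|w|^2)/(1+|w|^2)\in S^2$.
\item On tangent vectors along $u$, multiplication by $i$ means $u\wedge$. We write $\langle\cdot,\cdot\rangle$ for the Hermitian $L^2$ product and $\Pi$ for the tangential projection. We put $D_\alpha=\Pi\partial_\alpha$, $D=D_1-iD_2$ and $\Db=D_1+iD_2$.
\end{itemize}
We use the following standard facts \cite{Struwe,GuoHong,Harpes,GuoDing}.
\begin{enumerate}
\item[(F1)] The lifespan is lower semicontinuous on $\mathcal X$. Within it, the solution is smooth for $t>0$, depends in a $C^1$ way on the data, and loses energy at the rate $a\|u_t\|_2^2$.
\item[(F2)] If a smooth solution has $\|\nabla u(t)\|_{L^2(B_1)}\le\ve\ll1$ for $-1\le t\le0$, then $|\nabla^lu|\le C_l\ve$ on $B_{1/2}\times[-\frac12,0]$ for $l\ge1$. Blow-up occurs only by concentration of energy at finitely many points.
\item[(F3)] At each singular point, suitable rescalings of $u(t_n)$, for some $t_n\uparrow T$, converge in $H^1_{\rm loc}$ to a nonconstant harmonic map of finite energy.
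\end{enumerate}
We also use the local energy identity, which for a cut-off $\chi$ gives
\begin{equation}\label{locen}
\Big|\frac d{dt}\|\chi\nabla u\|_2^2+2a\|\chi u_t\|_2^2\Big|\le4\|\chi u_t\|_2\,\big\||\nabla\chi||\nabla u|\big\|_2 .
\end{equation}

\subsection{Complex form of the equation}
Set $q=\partial_1u+i\partial_2u$ and $\rho=\frac12(|\nabla u|^2-|q|^2)$. Then $Dq=\Delta u+|\nabla u|^2u$ and $[D_1,D_2]=-i\rho$, and $-\Db$ is the adjoint of $D$. Hence
\begin{gather}
u_t=\mu Dq,\qquad D_tq=\Db u_t=\mu(D_1^2+D_2^2-\rho)q,\label{qeq}\\
\|DX\|_2^2=\|D_1X\|_2^2+\|D_2X\|_2^2+\textstyle\int\rho|X|^2\label{boch}
\end{gather}
for compactly supported tangent fields $X$. For any $\R^3$-valued field $Z$,
\begin{equation}\label{proj}
\begin{aligned}
\Db(\Pi Z)&=\Pi(\partial_1Z+u\wedge\partial_2Z)-(Z\cdot u)q,\\
D(\Pi Z)&=\Pi(\partial_1Z-u\wedge\partial_2Z)-(Z\cdot u)(\partial_1u-i\partial_2u).
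\end{aligned}
\end{equation}
Where $u=\sigma(w)$ we have $q=2\,d\sigma(\db w)$, and \eqref{LLG} reads
\[
\Res w:=w_t-\mu\big(\Delta w-\mathcal N(w)\big)=0,\qquad\mathcal N(w)=\frac{8\bar w\,\partial w\,\db w}{1+|w|^2}.
\]

\begin{lemma}\label{dist}
Let $u$ and $\tilde u$ solve \eqref{LLG}, one of them up to an error $\mathcal R$. Put $\phi=\tilde u-u$ and $\KK=(|q|+|\tilde q|)(|\nabla u|+|\nabla\tilde u|)$. For a cut-off $\omega$,
\[
\frac d{dt}\|\omega\phi\|_2^2+a\|\omega(\tilde q-q)\|_2^2\lesssim\int(|\nabla\omega|^2+\omega^2\KK)|\phi|^2+\int\omega^2|\phi||\mathcal R|.
\]
\end{lemma}
\begin{proof}
By \eqref{qeq} and \eqref{proj},
\[
\int u_t\cdot Z=-\int\mu q\cdot(\partial_1Z+u\wedge\partial_2Z)+a\int(u\cdot Z)|q|^2 .
\]
Take $Z=\omega^2\phi$ and subtract this from the same identity for $\tilde u$. We have $u\wedge\phi=\tilde u\wedge\phi$ and
\[
\partial_1\phi+u\wedge\partial_2\phi=\tilde q-q-\phi\wedge\partial_2\tilde u,\qquad
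\partial_1\phi+\tilde u\wedge\partial_2\phi=\tilde q-q-\phi\wedge\partial_2u .
\]
Also $|u\cdot\phi|=|\tilde u\cdot\phi|=|\phi|^2/2$, and a unit vector tangent at one of $u,\tilde u$ has normal component at most $|\phi|$ at the other. So the triple products $\mu q\cdot(\phi\wedge\partial_2\tilde u)$ and $\mu\tilde q\cdot(\phi\wedge\partial_2u)$ are $O(\KK|\phi|^2)$. Finally, $\mu\tilde q-\mu q=(a-b\,u\wedge)(\tilde q-q)+O(|\phi||\tilde q|)$. Young's inequality concludes the proof.
\end{proof}

\subsection{One-bubble maps}
Identify $\sigma(w)$ with the line $[1:w]\subset\C^2$. Let $\mathbf P$ be the orthogonal projection onto the line $u$, and put $\mathbf A=(\db\mathbf P)\mathbf P$. This matrix is traceless and $\mathbf P\mathbf A=0$. It is linear in $q$, with coefficients smooth in $u$. For $\xi\in\C$, $p\ne0$ and $|c|\le\frac14$, put
\[
\la=|p|,\quad R=(\la^2+|z-\xi|^2)^{1/2},\quad U=\sigma\Big(c+\frac p{z-\xi}\Big),\quad\sv_U=\big(z-\xi,\ c(z-\xi)+p\big).
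\]
We call $u$ an \emph{$\ve$-bubble} on a ball if it has a lift $\sv=(s_0,s_1)$ there with $\db\sv=\mathbf A\sv$ and
\begin{equation}\label{bub}
\|q\|_\nu+\|\nabla(u-U)\|_\nu\le\ve,\qquad|u-U|\le\ve R^\gamma,\qquad|\sv-\sv_U|\le\ve R^{1+\gamma}.
\end{equation}
In particular $|\nabla u|\lesssim\la R^{-2}+\varrho$ with $\|\varrho\|_\nu\le\ve$. When a ball of radius $r$ is rescaled to unit size, $\ve$ becomes $\ve r^\gamma$.

\begin{lemma}\label{normal}
Let $\ve$ be small. Let $u$ be smooth on $\bar B_3$, with $\|q\|_{L^\nu(B_3)}\le\ve$, with $|u-e_3|\le\ve$ on $B_3\setminus B_\ve$, and of degree one relative to the boundary. Then $u$ is a $C\ve$-bubble on $B_2$, and $|\xi|+|p|+|c|\lesssim\ve$. The parameters depend continuously on $u\in W^{1,\nu}(B_3)$.
\end{lemma}
\begin{proof}
Solve $\mathbf M=I+\mathcal C[1_{B_3}\mathbf A\mathbf M]$ by contraction, so that $\|\mathbf M-I\|_{W^{1,\nu}(B_3)}\lesssim\ve$. Any local lift $\mathbf t$ of $u$ satisfies $\db\mathbf t-\mathbf A\mathbf t\in\C\mathbf t$. Hence $\mathbf M^{-1}u$ is a meromorphic function. It is $O(\ve)$ outside $B_\ve$ and has degree one. So it equals $f_0(z)/(z-\xi_0)$, where $|\xi_0|\le\ve$, $f_0$ is holomorphic, $|f_0|\lesssim\ve$ and $f_0(\xi_0)\neq0$. Put
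\[
\sv=\mathbf M\,(z-\xi_0,f_0),\qquad\sv_U=\mathbf M(\xi_0)\big(z-\xi_0,\ f_0(\xi_0)+f_0'(\xi_0)(z-\xi_0)\big).
\]
After both are multiplied by a constant $1+O(\ve)$, $\sv_U$ has the required form, with $|\xi-\xi_0|\lesssim\la\sim|f_0(\xi_0)|$. Then $|\sv|\sim R$ and
\[
|\sv-\sv_U|\lesssim R|\mathbf M-\mathbf M(\xi_0)|+\ve R^2,\qquad
|\nabla(u-U)|\lesssim|\nabla\mathbf M|+R^{-1}|\mathbf M-\mathbf M(\xi_0)|+\ve .
\]
Since $\nu>2$, the inequalities of Morrey and Hardy give \eqref{bub}.
\end{proof}

\begin{lemma}\label{hardy}
Let $u$ be an $\ve$-bubble on $B_1$, with $\ve$ small and $B_\la(\xi)\subset B_{1/4}$. Let $X$ be a tangent field supported in $B_1$, and let $\varrho\ge0$ with $\|\varrho\|_\nu\le1$. Then
\[
\|X\|_{H^1}+\big\||X||\nabla u|\big\|_2+\int\frac{|X|}R\Big(\frac\la{R^2}+\varrho\Big)\lesssim\|DX\|_2+\|X\|_2 .
\]
\end{lemma}
\begin{proof}
The first two terms are bounded by \eqref{boch}, because $\||q||X|\|_2\lesssim\ve\|X\|_{H^1}$. On $B_\la(\xi)$ we have $|\nabla U|\gtrsim\la^{-1}$, and $\||X||\nabla(u-U)|\|_2\lesssim\ve\|X\|_{H^1}$. So the mean of $|X|$ over $B_\la(\xi)$ obeys the same bound. By the Poincar\'e inequality, the mean over $B_{2^l\la}(\xi)$ obeys it up to a factor $1+l$. Summing over $l$ controls $\int|X|\la R^{-3}$. The term with $\varrho$ follows from the H\"older and Sobolev inequalities, since $R^{-1}$ is bounded in $L^r$ for $r<2$.
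\end{proof}

\subsection{A common window for nearby solutions}

\begin{lemma}\label{window}
Assume \eqref{simple} and let $\ve>0$. After a parabolic rescaling and a time shift that moves $T$ to $0$, there is a neighborhood $\UU$ of $u_0$ with the following property. For all data in $\UU$ and all $t\in[-2,2]$ within the lifespan, Lemma \ref{normal} applies around each $x_j$, after fixed isometries of $\R^2$ and rotations of $S^2$. Outside $\bigcup_jB_1(x_j)$, all derivatives are uniformly bounded.
\end{lemma}
\begin{proof}
Fix $x_j=0$. By \eqref{simple}, the bubble in (F3) has degree $\pm1$ and carries all the concentrated energy. After a reflection of $\R^2$ it is holomorphic. So $\|q(t_n)\|_{L^2(B_{2r_0})}$ is as small as we wish for $r_0$ small and $n$ large. By \eqref{qeq},
\begin{equation}\label{qloc}
\frac d{dt}\|\chi q\|_2^2+a\|\chi u_t\|_2^2\lesssim\big\||\nabla\chi|q\big\|_2^2 .
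\end{equation}
Thus $\|q\|_{L^2(B_{r_0})}$ stays small on a fixed interval around $T$, for all nearby solutions, as long as they exist. By \eqref{locen} and (F2), after shrinking the interval, their derivatives are bounded outside $\bigcup_jB_{r_0/4}(x_j)$.

Let $\chi$ be supported in $B_{r_0}$ and equal to $1$ on $B_{r_0/2}$. Test the second equation in \eqref{qeq} with $\chi^2|q|^{\nu-2}q$. Since $\nu-2=a/2$ and $-\rho\le|q|^2/2$,
\[
\frac1\nu\frac d{dt}\int\chi^2|q|^\nu+\frac a4\int\chi^2|q|^{\nu-2}\big|\nabla|q|\big|^2\le\frac12\int\chi^2|q|^{\nu+2}+C\int|\nabla\chi|^2|q|^\nu .
\]
Apply the embedding $W^{1,1}\subset L^2$ to $\chi|q|^{1+\nu/2}$. As $\|q\|_{L^2(B_{r_0})}$ is small, this absorbs the first term on the right. So $q$ is uniformly bounded in $L^\nu(B_{r_0/2})$.

Now rescale about $(0,T)$ by a factor $r\to0$, and consider $|t|\le4$. On balls of bounded radius, $\|q\|_\nu\lesssim r^\gamma$, and $\iint|u_t|^2\lesssim r^{2\gamma}$ by \eqref{qloc}. By \eqref{locen}, the energy measured with a fixed cut-off changes by $o(1)$. For $u$ itself, this energy is $o(1)$ at time $0$ if the cut-off vanishes near the singular points. By (F2), $u$ is therefore $o(1)$-close to a constant on $B_3\setminus B_\ve$, and we rotate this constant to $e_3$. The relative degree is one, because $\int_{B_3}\rho=4\pi+o(1)$ just before time $0$. Nearby solutions are close to $u$ on $[-4,-2]$, and the same estimates carry these properties forward.
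\end{proof}

From now on we work in this window, and $\xi_j,p_j,\la_j$ are the parameters given by Lemma \ref{normal}. The sets $\{u\cdot e_3<0\}$ and $\{u\cdot e_3<\frac12\}$ in $B_2$ both have area comparable to $\la_j^2$. Since $\|u(t)-u(t')\|_2\lesssim|t-t'|^{1/2}$,
\begin{equation}\label{lamc}
\la_j(t)\lesssim\la_j(t')+|t-t'|^{1/2}.
\end{equation}
By \eqref{bub}, energy does not concentrate while all $\la_j$ are bounded below. So blow-up in the window means that $\la_j\to0$ for some $j$. We call such indices \emph{singular}.

\section{Approximation and improvement}\label{s3}

\subsection{The estimate at one scale}
Fix an integer $K>\max\{K_0,1\}$. Let $\mathcal P$ be the space of complex polynomials in $(z,\bar z,t)$ of degree at most $2K-1$, with $t$ counted twice. For $v\in\mathcal P$ put $V=\sigma(v)$ and $F(t)=\db v(0,t)$. Let $I=[-1,t_1]$ with $-\frac12<t_1\le1$, let $\delta$ be small, and put $\ell=|\ln\delta|$. We say that a smooth solution $u$ on $B_1\times I$ satisfies $\mathrm H(\delta)$ with $v$ if:
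\begin{itemize}
\item each $u(t)$ is an $\ell^{-2}$-bubble on $B_1$, with continuous parameters, $|\xi|\le\delta\ell$ and $\|u-V\|_{L^2(B_1)}\le\delta$;
\item $|v(0,0)|\le\frac14$, $\|v-v(0,0)\|\le\ell^{-2}$, $\|\Res v\|_{C^{2K+2}(B_1\times[-1,1])}\le\delta$, and $\sup_{[-1,1]}|F|\le\delta\sqrt\ell$.
\end{itemize}
No lower bound on $\la$ is assumed.

Put $d=|u-V|$. Outside $B_{2\la}(\xi)$ write $u=\sigma(w)$ and $f=w-v$. There $|w|\le1$ and $|f|\sim d$. Let $\chi$ be a cut-off supported in $B_{3/4}$ and equal to $1$ on $B_{1/2}$. Let $\psi$ be $0$ on $B_{\delta^{1/2}}$, $1$ outside $B_{\delta^{1/4}}$, and affine in $\ln|z|$ in between. With $q_V$ the field $q$ of $V$, define
\begin{gather*}
Y=q_V-(1-\psi)q_V(0,t),\qquad X=q-\Pi Y,\qquad S=u_t-\Pi V_t,\\
e=\delta+\|q-q_V\|_{L^2(B_{3/4})},\qquad Q=e+\|\chi DX\|_2 .
\end{gather*}

\begin{prop}\label{step}
Assume $\mathrm H(\delta)$. On $I'=I\cap[-\frac12,\frac12]$ the following hold, with constants depending only on $a$ and $K$.
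\begin{enumerate}
\item[(a)] $|q|\lesssim|X|+\ell^{-2}R+\delta$, \ $\|\chi S\|_2\lesssim Q$, \ $\la\sqrt\ell+\|\chi X\|_2\lesssim\delta$, \ and $\int_{I'}Q^2dt\lesssim\delta^2$.
\item[(b)] On $B_{1/4}\setminus B_{3\la}(\xi)$ we have $f=\frac p{z-\xi}+f_1+O(\ell^{-2}\la/R)$, with $\|f_1\|_{H^1(B_{1/4})}\lesssim\delta$.
\item[(c)] $\operatorname{osc}_{I'}\xi\lesssim\delta$. There is a polynomial $g$ of degree at most $K$ with
\[
g'=2\mu F/\sqrt\ell,\qquad\|g\|\lesssim\delta,\qquad|\sqrt\ell\,p-g|\lesssim\delta/\sqrt\ell .
\]
\item[(d)] For each $r>0$, $d\lesssim\delta$ on $\{r\le|z|\le\frac12\}$, provided $\delta\le\delta(r)$.
\item[(e)] Let $t_1\ge0$, $\theta\le\frac1{16}$ and $\delta\le\delta(\theta)$. There is $P\in\mathcal P$ with $\|P\|\lesssim\delta$ such that the rescalings $u^+=u(\sqrt\theta z,\theta t)$ and $v^+=(v+P)(\sqrt\theta z,\theta t)$ satisfy
\[
\sup_{|t|\le1,\ \theta t\in I}\|u^+-\sigma(v^+)\|_{L^2(B_1)}+\|\Res v^+\|_{C^{2K+2}}\lesssim\theta^{-1/2}\|g(\theta\,\cdot)\|+\theta^K\delta .
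\]
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Relative energy estimates}
\textbf{Step 1.} We begin with bounds at a fixed time in $I$. On $B_{\la/2}(\xi)$ we have $d\gtrsim1$, so $\la\lesssim\delta$. Comparing $u$ and $V$ on an annulus gives $|c-v(0,0)|\lesssim\ell^{-2}$. Hence
\begin{equation}\label{dgrad}
d\lesssim\la/R+\ell^{-2},\qquad\int_{B_1}d\,|\nabla u|\lesssim\la+\delta/\ell .
\end{equation}
Next, $|\db f|\lesssim|q-q_V|+d$. Apply the identity $\|\nabla(\zeta f)\|_2=2\|\db(\zeta f)\|_2$ with $\zeta=\chi\,(|z-\xi|-2\la)_+$, and use $\|\nabla u\|_2\lesssim1$. This gives
\begin{equation}\label{wgrad}
\|\chi(R+\delta)\nabla(u-V)\|_2\lesssim e .
\end{equation}
By \eqref{bub}, $\oint_{|z-\xi|=2\la}f\,dz=2\pi ip+O(\ell^{-2}\la)$. Stokes' theorem then gives $\la\lesssim\oint_{|z-\xi|=r}|f|+r\|\db f\|_{L^2(B_{1/2}\setminus B_{2\la}(\xi))}$. Integrating against $dr/r$ over $(\delta^{1/2},\delta^{1/4})$, we get
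\begin{equation}\label{lamb}
\la\sqrt\ell\lesssim\delta+\|q-q_V\|_{L^2(B_{1/2})}\le e .
\end{equation}

\textbf{Step 2.} Since $F$ is a polynomial, $q_V(0,t)$ and its time derivative are $O(\delta\sqrt\ell)$. Also $\psi\le|z|\delta^{-1/2}$ and $\|\nabla\psi\|_2\lesssim\ell^{-1/2}$. Therefore
\begin{equation}\label{Yb}
|Y|\lesssim\ell^{-2}|z|\lesssim\ell^{-2}R+\delta,\qquad|Y\cdot u|+|q-q_V-X|\lesssim d+(1-\psi)\delta\sqrt\ell .
\end{equation}
Write $Z\approx Z'$ if $\|\chi(Z-Z')\|_2\lesssim e$. By \eqref{wgrad} and \eqref{Yb},
\[
|Y\cdot u||\nabla u|\le|Y||\nabla(u-V)|+|Y\cdot u||\nabla V|\approx0 .
\]
Apply \eqref{proj} to $Y$ and to $V_t$. Replacing $u\wedge$ by $V\wedge$ costs $O(d)$, and $|\Pi V|\le d$. Since $d|q|\lesssim|q-q_V|+d$, and $V$ solves \eqref{LLG} up to $O(\delta)$, we find $\mu D(\Pi Y)\approx\Pi V_t$ and $\Db(\Pi V_t)\approx\Pi Y_t$. With \eqref{qeq}, this gives
\[
S\approx\mu DX,\qquad D_tX=\Db u_t-\Pi Y_t+(Y\cdot u)u_t\approx\Db S+O(|S|).
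\]
Thus $\|\chi S\|_2\lesssim Q$. Testing with $\chi^2X$ yields, for some $c_0>0$,
\begin{equation}\label{E2}
\frac d{dt}\|\chi X\|_2^2+c_0Q^2\lesssim e^2 .
\end{equation}
Also, for the field $\chi X$, the left side of Lemma \ref{hardy} is $O(Q)$.

\textbf{Step 3.} Apply Lemma \ref{dist} to $u$ and $V$, with $\omega$ supported in $B_{7/8}$ and equal to $1$ on $B_{3/4}$. For $t\ge-\frac78$, (F2) bounds $\KK$ on $B_{7/8}\setminus B_{1/4}$. On $B_{1/4}$ we have $\KK\lesssim(|X|+R+\delta\sqrt\ell)(|\nabla u|+1)$. The three contributions to $\int\KK d^2$ are $O(\delta Q)$: the first by Lemma \ref{hardy}, the second by \eqref{wgrad}, and the third by \eqref{dgrad} and \eqref{lamb}. So
\begin{equation}\label{E1}
\frac d{dt}\|\omega d\|_2^2+c_0e^2\lesssim\delta Q .
\end{equation}
Put $\vartheta=t+\frac78$ and fix a small $c_1>0$. By \eqref{E2}, \eqref{E1} and $\|\omega d\|_2\le\delta$,
\[
\frac d{dt}\big(\vartheta^2\|\omega d\|_2^2+c_1\vartheta^4\|\chi X\|_2^2\big)+c_0c_1\vartheta^4Q^2\lesssim\delta^2+\vartheta^2\delta Q .
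\]
Young's inequality, with \eqref{lamb} and \eqref{Yb}, proves (a). It also gives $\|\db f\|_{L^2(B_{1/2}\setminus B_{2\la}(\xi))}\lesssim\delta$.

For (b), cut $f$ off between radii $\frac14$ and $\frac12$, and apply the Cauchy-Pompeiu formula outside $B_{2\la}(\xi)$. The area term is $f_1$. By \eqref{bub}, the boundary term is $p/(z-\xi)+O(\ell^{-2}\la/R)$.

\subsection{The reduced equation}
Starting from $t^0=-\frac12$, let $t^{l+1}$ be the first time after $t^l$ at which $|\xi-\xi(t^l)|+|p-p(t^l)|=\la_l/10$, where $\la_l=\la(t^l)$. Between $t^l$ and $t^{l+1}$, $c$ and $V$ vary by $O(\ell^{-2})$, while the bubble changes by a definite amount on its own scale. Hence
\begin{equation}\label{motion}
\la_l\lesssim\big\|(u-V)(t^{l+1})-(u-V)(t^l)\big\|_{L^2(B_{4\la_l}(\xi(t^l)))} .
\end{equation}
Since $\partial_t(u-V)=S+O(d)$, the right side is $O(\int_{t^l}^{t^{l+1}}Q)$. For the last, incomplete interval we use $\la\lesssim\delta$. So $\sum_l\la_l\lesssim\delta$, and $\operatorname{osc}\xi\lesssim\delta$.

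Let $\zeta$ be a standard radial cut-off about $\xi$ that is supported in $\{3\la\le|z-\xi|\le\frac15\}$ and equals $1$ on $\{4\la\le|z-\xi|\le\frac18\}$. By (b), and since $\la|\ln(\delta/\la)|\lesssim\delta$,
\begin{equation}\label{mom}
\mathfrak m(t):=\int\frac{f\,\zeta}{\overline{z-\xi}}=2\pi\ell\,p(t)+O(\delta).
\end{equation}
On $[t^l,t^{l+1}]$ let $\mathfrak m_l(t)$ be the same integral with $(\xi,\la)$ frozen at $t^l$. Both kernels annihilate constants, they differ by $O(\la/R^2)$, and $f$ is a constant plus $O(\la/R+R^\gamma)$. So $\mathfrak m_l-\mathfrak m=O(\la_l)$.

We have $f_t=4\mu\,\partial\db f-\mu(\mathcal N(w)-\mathcal N(v))-\Res v$. The last term contributes $O(\delta)$ to $\mathfrak m_l'$. After an integration by parts, the first contributes $-2\mu\int\db f\,\zeta'(r)/r$, where $r$ is the distance to the frozen center. The outer ramp of $\zeta$ gives $O(\delta)$. On the inner ramp, $\int\zeta'/r=2\pi$ and $\db f=-F+O(|X|+\delta)$. By Lemma \ref{hardy}, the first term therefore contributes $4\pi\mu F+O(Q)$. For the middle term,
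\[
|\mathcal N(w)-\mathcal N(v)|\lesssim(|\nabla f|+d)(|X|+\ell^{-2}R+\delta)+\ell^{-2}|\db f| .
\]
We integrate this against $R^{-1}$ over the support of $\zeta$.
\begin{itemize}
\item The part with $|X|$ is $O(Q)$ by Lemma \ref{hardy}.
\item The part with $\ell^{-2}R$ is $O(Q)$, since $\int|\nabla f|\lesssim e\sqrt\ell$ by \eqref{wgrad}.
\item The part with $\delta$ is $O(\delta)$, since $\int|\nabla u|/R\lesssim1$.
\item The last part is $O(Q)$ by \eqref{Yb}, Lemma \ref{hardy} and $\int d/R\lesssim\delta\sqrt\ell$.
\end{itemize}
Hence $\mathfrak m_l'=4\pi\mu F+O(Q)$. Summing over $l$ and using \eqref{mom},
\[
\ell\,p(t)=\ell\,p(-\tfrac12)+2\mu\int_{-1/2}^tF+O(\delta).
\]
This proves (c).

\subsection{Improvement of the body}\label{s34}
We prove (d) and (e) by compactness. Take a sequence with $\delta\to0$. We may assume that $t_1$ converges and that $\Res v/\delta\to\mathcal R$ in $C^{2K+1}$. By (F2), the derivatives of $u$ tend to zero away from $z=0$ and from the parabolic boundary. So $f/\delta$ solves a linear parabolic system whose lower order coefficients tend to zero. A subsequence converges, locally uniformly away from $z=0$ and up to the final time, to a solution of
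\[
W_t=4\mu\,\partial\db W-\mathcal R .
\]
Moreover $W\in L^\infty_tL^2_x$, and $\db W\in L^2_{t,x}$ near $z=0$ for $t>-\frac34$, by Step 3. Testing with logarithmic cut-offs, whose gradients tend to zero in $L^2$, shows that the equation holds across $z=0$. Interior estimates then bound the derivatives of $W$ up to parabolic order $2K+1$ on $B_{1/2}\times I'$. This proves (d).

Let $P/\delta\in\mathcal P$ be the Taylor polynomial of $W$ at $(0,0)$. By (b), $\|f_1\|_{L^2(B_r)}\lesssim\sqrt r\,\delta$, and $\la=o(\delta)$ by (a). So, uniformly on $I'$,
\[
\Big\|f-\delta W-\frac p{z-\xi}\Big\|_{L^2(B_{1/4}\setminus B_{3\la}(\xi))}=o(\delta).
\]
The core $B_{3\la}(\xi)$ contributes $O(\la)$ to the $L^2$ distance. The pole contributes $O(\la|\ln\la|^{1/2})$, which is at most $C|g(t)|+o(\delta)$ by (c). On $B_{\sqrt\theta}\times\{|t|\le\theta\}$ we have $|\delta W-P|\lesssim\theta^K\delta$. Rescaling gives the first bound in (e).

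Finally, $\Res(v+P)=\Res v+(\partial_t-\mu\Delta)P+o(\delta)$ in $C^{2K+2}$. This function is $O(\delta)$ in $C^{2K+2}$, and its Taylor coefficients of parabolic degree at most $2K-3$ are $o(\delta)$. Since $\Res v^+=\theta\,\Res(v+P)(\sqrt\theta z,\theta t)$, the second bound follows. \qed

\section{Asymptotics at a singular point}\label{s4}

\subsection{Iteration}
We fix a small $\theta$, depending on $a,K,N$, and then a small $\ve$ in Lemma \ref{window}. From now on constants may depend on $\theta$ and $\ve$ unless we say otherwise. Put $h_m=\theta^m$.

Fix a solution with data in $\UU$, an index $j$, a base time $t_0\in[-1,1]$, and a final time at least $t_0$ within the lifespan. At step $m$ we consider $u(\xi(t_0)+\sqrt{h_m}z,\,t_0+h_mt)$ for $|t|\le1$, up to the final time. At step $0$, $\mathrm H(\delta_0)$ holds with $v_0=0$ and $\delta_0=C\ve$.

Suppose $\mathrm H(\delta_m)$ holds with $v_m$, and let $g_m$ be given by Proposition \ref{step}. If $|g_m(0)|>\theta\delta_m$, we stop and set $M=m$. Otherwise we put $v_{m+1}=v_m^+$ and
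\begin{equation}\label{rec}
\delta_{m+1}=A_0\theta^{-1/2}\|g_m(\theta\,\cdot)\|+\theta^{K-1/4}\delta_m ,
\end{equation}
where $A_0$ is large and independent of $\theta$. In this case $\|g_m(\theta\,\cdot)\|\le C\theta\delta_m$ with $C$ independent of $\theta$. So $\theta^K\delta_m\le\delta_{m+1}\le\delta_m/2$, and $\ell_m=|\ln\delta_m|\sim1+m$.

We check $\mathrm H(\delta_{m+1})$. The $L^2$ distance and the residual are controlled by (e), and $\xi$ by (c). By (c) again, $\sup|F_{m+1}|\le C\sqrt{\ell_m/\theta}\,\|g_m(\theta\,\cdot)\|+C\delta_m\le\delta_{m+1}\sqrt{\ell_{m+1}}$. The nonconstant part of $v_{m+1}$ has norm at most $\sqrt\theta(\ell_m^{-2}+C\delta_m)$, and the constant part changes by $O(\delta_m)$. The constant in \eqref{bub} is $C\ve h_{m+1}^{\gamma/2}\le\ell_{m+1}^{-2}$.

We call this procedure the \emph{run} based at $t_0$. Put $G_m=\sqrt{h_m/\ell_m}\,g_m$ and $\Delta_m=\sqrt{h_m/\ell_m}\,\delta_m$. For $m\le M$ and $|t|\le\frac12$, up to the final time,
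\begin{equation}\label{poly}
|p(t_0+h_mt)-G_m(t)|\le C\Delta_m/\sqrt{\ell_m},\qquad\|G_m\|\le C\Delta_m .
\end{equation}
In particular $M\to\infty$ uniformly as $\la(t_0)\to0$. Comparing two consecutive steps on $[-\frac12,0]$ gives
\begin{equation}\label{Grec}
\|G_{m+1}-G_m(\theta\,\cdot)\|\le C\Delta_m/\sqrt{\ell_m}\qquad(m<M).
\end{equation}
These constants $C$ do not depend on $\ve$, so the errors are as small as we like relative to $\Delta_m$.

Call $m$ \emph{dominant} if $\|G_m\|\ge c_*\Delta_m$, where $c_*=\theta^{K+1/4}/A_0$. Put $x=\|G_m(\theta\,\cdot)\|/\Delta_m$. By \eqref{rec}, $\Delta_{m+1}\le(A_0x+\theta^{K+1/4})\Delta_m$. If $m$ is not dominant, this gives $\Delta_{m+1}\le\theta^K\Delta_m$. If $m$ is dominant, then $x\ge\theta^Kc_*$, and by \eqref{Grec}
\[
\frac{\|G_{m+1}\|}{\Delta_{m+1}}\ge\frac{x/2}{A_0x+\theta^{K+1/4}}\ge c_* .
\]
So dominance passes from $m$ to $m+1$.

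This is the only place where \eqref{finite} is used. Since $\la_j\gtrsim\|\nabla u\|_\infty^{-1}$ and $K>K_0$, for any $C_*$ there is $t'\in(-\frac14,0)$ with $\la_j(t')>C_*|t'|^K$ for all $j$. Put $T_1=|t'|/4$. Shrink $\UU$ so that this inequality holds for all data in $\UU$, and so that all lifespans exceed $-T_1$. Let $m_1$ be the largest index with $h_{m_1}\ge4|t'|$. If $|t_0|\le2T_1$ and $m_1\le M$ were not dominant, then $\Delta_{m_1}\le h_{m_1}^K\Delta_0$. By \eqref{poly} we would get $\la_j(t')\lesssim|t'|^K$, which is false for $C_*$ large. Hence
\begin{equation}\label{dom}
\Delta_m\lesssim\|G_m\|\quad\text{for }m_1\le m\le M,\ \text{ in every run with }|t_0|\le2T_1 .
\end{equation}

\subsection{Integer rates}
Fix a time $t_*$ and centers $x_j$, $j\in\mathcal J$. From here on $x_j$ denotes the position of the $j$th bubble at time $t_*$. Rescale parabolically by $h_m$ about $t_*$. We call $J=\pm[\frac\theta2,\frac12]$ the future or past \emph{slab} $m$. It is \emph{regular} if:
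\begin{enumerate}
\item[(R1)] around each center, the conditions in $\mathrm H(\delta_j)$ and the conclusions (a)--(d) of Proposition \ref{step} hold on $J$, with $|\ln\delta_j|\sim m$ and $\la_j\sim\delta_j/\sqrt m$;
\item[(R2)] $|\nabla u|+|\nabla^2u|\lesssim m^{-2}$ at distance at least $\frac1{16}$ from the centers.
\end{enumerate}
We consider two situations.
\begin{enumerate}
\item[(A)] $\bar u$ is a classical solution with data in $\UU$ and lifespan $t_*\le T_1$, and $\mathcal J$ is its set of singular indices.
\item[(B)] $\bar u$ is a limit in $C_tL^2_{\rm loc}$ of solutions $u^n$ with data in $\GG$ that converge in $\UU$. Here $t_*\in[-T_1,T_1]$, and $\mathcal J$ is the set of $j$ with $\la^n_j(t_*)\to0$.
\end{enumerate}
In (B), the area comparison before \eqref{lamc} shows that $\mathcal J$ is determined by $\bar u(t_*)$, and that the other $\la_j^n(t_*)$ are bounded below. If $\mathcal J$ is empty, then \eqref{lamc} and (F2) give smooth convergence near $t_*$.

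\begin{prop}\label{rates}
In both situations, for each $j\in\mathcal J$ there are $x_j$, an integer $k\in[1,K]$, and numbers $a_m\ne0$ with $a_{m+1}/a_m\to\theta^k$, such that
\begin{equation}\label{mono}
p_j(t_*+h_mt)=a_m\big(t^k+o(1)\big)\quad\text{for }\tfrac\theta2\le|t|\le\tfrac12,\quad\text{as }m\to\infty .
\end{equation}
This holds on each side of $t_*$ on which $\bar u$ is defined. For large $m$ the slabs are regular, with $\sqrt{h_m}\,\delta_{j,m}\sim\sqrt m\,|a_m|$ and rescaled centers $|\xi_j|\lesssim\delta_{j,m}$. The conditions in $\mathrm H(\delta_{j,m})$ also hold for $-1\le t<0$. In (B), $\bar u$ is smooth near time $t_*$ except at the points $(x_j,t_*)$.
\end{prop}
\begin{proof}
In (A) take runs based at times $t_n\uparrow t_*$. In (B) take the runs of $u^n$ based at $t_*$, with final time $T_1$. In both cases $M\to\infty$. Along a diagonal subsequence, the centers converge to $x_j$, and $v_m,\delta_m,G_m$ converge for each $m$. By \eqref{Grec} and \eqref{dom}, the limits satisfy
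\[
G_{m+1}=G_m(\theta\,\cdot)+o(\|G_m\|),\qquad\|G_m\|\sim\Delta_m .
\]
For each $l$, consider the ratio of the norm of the terms of degree at most $l$ to the norm of the remaining terms. Up to the $o(\|G_m\|)$ errors, it is multiplied by at least $1/\theta$ at each step. So it tends to $0$ or to $\infty$. Hence $G_m=a_m(t^k+o(1))$ for one $k$, and $a_{m+1}/a_m\to\theta^k$. By \eqref{poly}, $G_m(0)=o(\Delta_m)$, so $k\ge1$.

By \eqref{poly}, $\la^n_j$ is bounded below on each slab with $m$ large. The convergence is therefore smooth there. This gives \eqref{mono} and (R1).

It also gives $\la_j+|\xi_j-x_j|\lesssim h^{3/4}$ for $|t-t_*|\le h$, and the same for $u^n$ with $n$ large. Let $|t-t_*|\le h_m$, and let $r=|z-x_j|\ge\sqrt{h_m}/16$ be small. By \eqref{bub}, the energy in $B_{r/2}(z)$ is $O(r^{2\gamma})$ during $[t-r^2,t]$. So (F2) gives $|\nabla^l\bar u|\lesssim r^{\gamma-l}$. At a fixed distance from the centers the derivatives are bounded. This proves (R2) and the last assertion.
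\end{proof}

\section{Stability and linear theory on regular slabs}\label{s5}

In this section we work on a regular slab $m$, in rescaled variables. The symbol $o(1)$ refers to $m\to\infty$, uniformly in the solution. Let $\chi_j$ be a cut-off equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$ around the $j$th center. We drop the index when we work near one center. With several centers, $Q/\delta$ stands for $\sum_jQ_j/\delta_j$, and with two solutions $Q$ is the sum of the two quantities. By (a), $Q/\delta\ge1$ and $\int_J(Q/\delta)^2\lesssim1$.

\subsection{Decomposition of a perturbation}
The field $E=d\sigma_w(s_0^{-2})$ extends to a tangent field along $u$ with $|E|=2|\sv|^{-2}\sim R^{-2}$. Since $\db\sv\perp\sv$, we have $\Db E=0$. By \eqref{bub}, $pE=-\partial_1U+o(\la R^{-2})$. We treat two kinds of perturbation on $B_{1/4}$ together.
\begin{enumerate}
\item[(I)] $\phi=\Omega E$ is a tangent field. We put $\tilde u=u$ and $\mathfrak h=|\Db\phi|$.
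\item[(II)] $\phi=\tilde u-u$, where both maps obey the bounds of a regular slab, $|\tilde\xi-\xi|+|\tilde p-p|=o(\la)$ and $\tilde c-c=o(1)$. We put $\Omega=\det(\sv,\tilde\sv)$ and $\mathfrak h=|\tilde q-q|$.
\end{enumerate}
In (II), $|\phi|=2|\Omega|/(|\sv||\tilde\sv|)$ and $\tilde\sv=\sv+o(R)$. Also $\db\Omega=\det(\sv,(\tilde{\mathbf A}-\mathbf A)\tilde\sv)$, because $\mathbf A$ is traceless. So in both cases
\[
\phi=\Omega E+o(|\phi|),\qquad R^{-2}|\db\Omega|\lesssim\mathfrak h+|q||\phi| .
\]

\begin{lemma}\label{decomp}
Let $H=\|\mathfrak h\|_{L^2(B_{1/4})}$. Suppose $\|\phi\|_{L^2(B_{1/4})}\le\Lambda$ and $|\int_{B_{1/8}}\phi\cdot\nabla U|\lesssim\Lambda/\sqrt m$. Then $\Omega=\alpha+\beta(z-\xi)+R^2\phi_1$ on $B_{1/8}$, where $\alpha,\beta\in\C$ and, for every $r<\infty$,
\[
A:=|\alpha|/\la+|\beta|\lesssim\Lambda/\sqrt m+\la^{2/3}H,\qquad\|\phi_1\|_{r}\lesssim_r\Lambda+H .
\]
Moreover,
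\begin{equation}\label{Kest}
\int_{B_{1/8}}\KK|\phi|^2\le o(1)\big(H^2+\Lambda^2Q/\delta\big).
\end{equation}
\end{lemma}
\begin{proof}
Put $H_1=\Lambda+\|R^{-2}\db\Omega\|_{L^2(B_{1/4})}$ and
\[
\Omega_1=\mathcal C\big[1_{B_\la(\xi)}\db\Omega\big]+(z-\xi)^2\,\mathcal C\big[1_{B_{1/4}\setminus B_\la(\xi)}(z-\xi)^{-2}\db\Omega\big].
\]
Then $\|R^{-2}\Omega_1\|_r\lesssim H_1$. The function $\Omega-\Omega_1$ is holomorphic on $B_{1/4}$, with $L^2$ norm $O(H_1)$. Its Taylor expansion at $\xi$ gives the decomposition, with $\|\phi_1\|_r\lesssim H_1$.

Pair $\phi$ with $\nabla U$, and use that $\alpha E$ is close to $-(\alpha/p)\partial_1U$. This gives
\[
|\alpha|/\la\lesssim\Lambda/\sqrt m+|\beta|+\la^{2/3}H_1 .
\]
Next take $L^2$ norms on $B_{\la^{5/6}}(\xi)$. There $(z-\xi)E$ has norm comparable to $\sqrt m$, and $\phi_1$ has norm $O(\la^{2/3}H_1)$. So
\[
\sqrt m\,|\beta|\lesssim\Lambda+|\alpha|/\la+\la^{2/3}H_1 .
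\]
Together these give $A\lesssim\Lambda/\sqrt m+\la^{2/3}H_1$.

By (a), $\|q/R\|_{L^2(B_{1/8})}\lesssim\delta/\la\lesssim\sqrt m$. Since $|\phi|\lesssim A/R+|\phi_1|$, we get $H_1\lesssim\Lambda+H+\sqrt mA+m^{-2}H_1$. Hence $H_1\lesssim\Lambda+H$.

Finally, on $B_{1/8}$, H\"older's inequality gives $\int\KK|\phi_1|^2\lesssim m^{-2}H_1^2$ and $\int\KK R^{-2}\lesssim\sqrt m/\la$. By (a) and Lemma \ref{hardy}, also $\int\KK R^{-2}\lesssim Q/\la$. Therefore
\[
A^2\int\KK R^{-2}\lesssim\frac{\Lambda^2Q}{m\la}+\la^{1/3}\sqrt m\,H^2 .
\]
As $m\la\sim\sqrt m\,\delta$, this proves \eqref{Kest}.
\end{proof}

\subsection{The distance between two solutions}
For small $y=(y_j)_{j\in\mathcal J}$, put $u^y(z)=u(z+\sum_j\chi_j(z)y_j)$.

\begin{prop}\label{stab}
Let $J$ be regular for $u$ and $\tilde u$, with the same centers, and let $\tilde u-u\in L^2(\R^2)$. Near each center assume $\tilde p/p=1+o(1)$ and $|\xi|+|\tilde\xi|+\|\tilde u-u\|_{L^2(B_1)}\lesssim\delta$. Define
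\[
\Lambda(t)^2=\min\Big\{\|\tilde u-u^y\|_{L^2(\R^2)}^2+\frac{|y|^2}m\ :\ |y_j-(\xi_j-\tilde\xi_j)|\le\la_j\text{ for all }j\in\mathcal J\Big\}.
\]
Then $\Lambda(t')\le(1+o(1))\Lambda(t)$ for $t\le t'$ in $J$.
\end{prop}
\begin{proof}
The functional splits over the centers. Near one center put $y^*=\xi-\tilde\xi$ and $d^*=|\tilde u-u^{y^*}|$. Then $d^*\lesssim o(1)\la/R+m^{-2}$ and $\|d^*\|_{L^2(B_{1/2})}\lesssim\delta$. As in \eqref{dgrad}, $\int_{B_{1/2}}d^*|\nabla u^y|=o(\la)$ for all admissible $y$. Also $\|u^y-u^{y^*}\|_2\gtrsim|y-y^*|$ and $|y^*|/m=o(\la)$. So the functional exceeds its value at $y^*$ by at least $c_0|y-y^*|^2-o(\la)|y-y^*|$. Every minimizer thus has $y=y^*+o(\la)$, and is interior.

Fix a minimizer and put $\phi=\tilde u-u^y$. Stationarity in $y$, with \eqref{bub} and $|y|\le\sqrt m\Lambda$, gives $|\int_{B_{1/8}}\phi\cdot\nabla U(\cdot+y)|\lesssim\Lambda/\sqrt m$. So Lemma \ref{decomp} applies to $u^y$ and $\tilde u$. By (R2), $u^y$ with $y$ frozen solves \eqref{LLG} up to an error $O(m^{-2}|y|)$, supported where $\nabla\chi_j\neq0$. Lemma \ref{dist} with $\omega\to1$, together with \eqref{Kest}, bounds the upper right derivative of the continuous function $\Lambda^2$ by $o(1)\Lambda^2Q/\delta$. Integrate over $J$.
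\end{proof}

\subsection{An invariant cone for the linearized flow}
By \eqref{qeq}, the linearized equation is
\begin{equation}\label{lin}
D_t\phi=\mu D\Db\phi+\mathcal B\phi,\qquad|\mathcal B\phi|\lesssim|q||\nabla u||\phi| .
\end{equation}
Let $J=[-\frac12,-\frac\theta2]$. The fields $\mathbf T=(\chi_j\partial_\alpha u)_{j,\alpha}$ solve \eqref{lin} up to $O(m^{-2})$, supported where $\nabla\chi_j\ne0$. Let $\omega=\min\{1,e^{1-\operatorname{dist}}\}$, where $\operatorname{dist}$ is the distance to the centers. For a solution $\phi$ of \eqref{lin}, define
\[
\Lambda^2=\min_y\Big(\|\omega(\phi-y\cdot\mathbf T)\|_2^2+\frac{|y|^2}m\Big).
\]
Let $y(t)$ be the minimizer, and put $\phi^\flat=\phi-y\cdot\mathbf T$. Near each center put $\mathcal A=\{\delta\ell^2<|z|<1/\ell\}$, and define the tangent field $\Psi$ by
\[
\langle\phi,\Psi\rangle=\int_{\mathcal A}\frac{d\sigma^{-1}\phi}{\bar z}\quad\text{for all tangent fields }\phi .
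\]
Then $\|\Psi\|_2\sim\sqrt m$. After normalization in $L^2$, $\Psi$ is $o(1)$-close to $(z-\xi)E\,1_{B_r}$, for any fixed $r\le\frac18$. Also $\langle\mathbf T,\Psi\rangle=o(1)$. The \emph{core coordinates} of $\phi$ are
\[
\kappa=\Big(\frac{\langle\phi,\Psi_j\rangle}{\|\Psi_j\|_2},\ \frac{y_j}{\sqrt m}\Big)_{j\in\mathcal J}.
\]
Both $\Lambda$ and $\kappa$ scale like a length. When we compare different slabs, we measure them in the same units.

\begin{prop}\label{cone}
There is $C_1\ge1$, independent of $\theta$, such that the following holds for $\theta$ small and $m$ large. Suppose $\Lambda\le2C_1|\kappa|$ at the start of a regular slab. Then throughout the slab $\Lambda\lesssim|\kappa|$, and $|\kappa|$ changes by a factor $1+o(1)$. At its end, the quantities of the next slab satisfy $\Lambda^+\le2C_1|\kappa^+|$ and $|\kappa^+|=(1+o(1))|\kappa|$.
\end{prop}
\begin{proof}
Let $\Lambda_0=\Lambda(-\frac12)$ and $H=\|\omega\Db\phi^\flat\|_2$.

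\textbf{Step 1.} Minimality gives $\int\phi^\flat\cdot\mathbf T=y/m$. So Lemma \ref{decomp} applies to $\phi^\flat$. Test \eqref{lin} with $\omega^2\phi^\flat$, keeping $y$ frozen. By \eqref{Kest},
\[
\frac d{dt}\Lambda^2+\frac a2H^2\le\big(C+o(1)Q/\delta\big)\Lambda^2,
\]
where $C$ depends only on $a$. Hence $\sup\Lambda^2+\int H^2\le C\Lambda_0^2$ with $C$ independent of $\theta$, and $\iint\omega^2\KK|\phi^\flat|^2=o(\Lambda_0^2)$.

\textbf{Step 2.} We claim that $\int_J|y'|\lesssim\Lambda_0$. Differentiate $\int\phi^\flat\cdot\mathbf T=y/m$ and use \eqref{lin} for both factors. The Gram matrix of $\mathbf T$ is $4\pi I+o(1)$, so
\[
|y'|\lesssim H\|\Db\mathbf T\|_2+\Lambda+\sum_j\int_{B_{1/8}}|q||\nabla u|^2|\phi^\flat| .
\]
Since $\Db\partial_\alpha u=D_\alpha X+D_\alpha(\Pi Y)$, we have $\|\Db\mathbf T\|_2\lesssim Q+1$. In the integral insert
\[
|q|\lesssim|X|+R+\delta,\qquad|\nabla u|^2\lesssim\la^2R^{-4}+\varrho^2,\qquad|\phi^\flat|\lesssim A/R+|\phi_1| .
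\]
Lemma \ref{hardy} and H\"older's inequality bound it by $C(AQ/\la+(1+\la^{-1/2}Q)\|\phi_1\|_r)$, with $r$ large. So $|y'|\lesssim(\Lambda+H)Q/\delta$, and the claim follows. In particular $y/\sqrt m$ changes by $o(\Lambda_0)$.

\textbf{Step 3.} We show that $|\langle\phi,\Psi\rangle|/\|\Psi\|_2$ also changes by $o(\Lambda_0)$. Fix a small $r$. Let $\varsigma$ denote any quantity that tends to zero when first $m\to\infty$ and then $r\to0$. Let $\zeta$ be the logarithmic cut-off equal to $1$ on $B_{r^2}$ and to $0$ outside $B_r$, and put $Z=\zeta\,\Pi V$.

Outside the core, $\Pi V=-d\sigma(f)+O(d^2)$. So (b) and \eqref{dgrad} give
\begin{equation}\label{Zapp}
\|Z+p(z-\xi)E\|_{L^2(B_r)}\le\varsigma\delta,\qquad\|Z\|_2\sim\delta .
\end{equation}
By \eqref{proj},
\[
|\Db(\Pi V)|\lesssim|X|+m^{-2}d+(1-\psi)\delta\sqrt m,\qquad|D_t(\Pi V)|\lesssim|S|+d .
\]
We have $\|X\|_{L^2(B_r)}\lesssim\sqrt r\,Q$, and $\|d\,\nabla\zeta\|_2\le\varsigma\delta$ by (d). Therefore
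\[
\|\Db Z\|_2\le\varsigma Q,\qquad\|D_tZ\|_2\lesssim Q .
\]
Also $\langle\mathbf T,Z\rangle=o(\delta)$ by \eqref{dgrad}, and $\int\KK|Z|^2\lesssim\delta Q$ as in \eqref{E1}.

Put $\mathfrak n=\langle\phi^\flat,Z\rangle$. Then
\[
\mathfrak n'=-\mu\langle\Db\phi^\flat,\Db Z\rangle+\langle\mathcal B\phi^\flat,Z\rangle-y'\cdot\langle\mathbf T,Z\rangle+\langle\phi^\flat,D_tZ\rangle .
\]
By Steps 1 and 2, the first three terms have $L^1(J)$ norm at most $\varsigma\delta\Lambda_0$. By Lemma \ref{decomp} and \eqref{Zapp},
\begin{equation}\label{along}
\big\|\phi^\flat-\mathfrak n\,\|Z\|_2^{-2}Z\big\|_{L^2(B_r)}\le\varsigma(\Lambda+H).
\end{equation}
So the last term equals $\mathfrak n\langle Z,D_tZ\rangle/\|Z\|_2^2$, up to an error of the same size. The real part of $\langle Z,D_tZ\rangle/\|Z\|_2^2$ is $(\ln\|Z\|_2)'$. Hence $|\mathfrak n|/\|Z\|_2$ changes by at most $\varsigma\Lambda_0$. By \eqref{Zapp}, it differs from $|\langle\phi,\Psi\rangle|/\|\Psi\|_2$ by at most $\varsigma\Lambda_0$. Letting $r\to0$, we conclude that $|\kappa|$ changes by $o(\Lambda_0)$.

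\textbf{Step 4.} Apply the compactness argument of Subsection \ref{s34} to $d\sigma^{-1}\phi/\Lambda_0$. Away from the centers $y\cdot\mathbf T=o(\Lambda_0)$, and Step 1 supplies the two $L^2$ bounds. We get $|\phi^\flat|\le C\Lambda_0$ for $r\le|z|\le\frac12$, $t\ge-\frac14$ and $m$ large, with $C$ independent of $r$ and $\theta$.

The weight of the next slab is $\omega^+=\min\{1,e^{1-\operatorname{dist}/\sqrt\theta}\}$. Its $L^2$ norm is $O(\sqrt\theta)$, and $\omega^+\le C\sqrt\theta\,\omega$ where $\operatorname{dist}\ge\frac12$. Together with \eqref{along}, this bounds the mean of $\|\omega^+\phi^\flat\|_2$ over $[-\theta,-\frac\theta2]$ by $C|\kappa|+(C\sqrt\theta+o(1))\Lambda_0$.

Repeat the energy estimate of Step 1 on this interval, with the weight $\omega^+$. We have $|\nabla\omega^+|^2\le(\omega^+)^2/\theta$, and the interval has length $\theta/2$. So the growth factor is independent of $\theta$. The term with $y'$ is $o(\Lambda_0^2)$, because $\int(\omega^+)^2\phi^\flat\cdot\mathbf T=o(\Lambda_0)$. Finally, $\|\mathbf T^+-\mathbf T\|_2\lesssim m^{-2}$, and the normalized fields $\Psi^+$ and $\Psi$ are $o(1)$-close. So at the end of the slab
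\[
\kappa^+=\kappa+o(\Lambda_0),\qquad\Lambda^+\le C_1|\kappa|+\big(C_1\sqrt\theta+o(1)\big)\Lambda_0 ,
\]
with $C_1$ independent of $\theta$. The proposition follows if $C_1\sqrt\theta\le\frac14$.
\end{proof}

\section{Completion of the proofs}\label{s6}

\subsection{Steering the bubble}
Let $u$ be a solution as in (A), and shift time so that $t_*=0$. We use the notation of Proposition \ref{rates}. Put $t_m=-h_m/2$, so that the past slab $m$ is $[t_m,t_{m+1}]$. Put $L_{j,m}=\sqrt{h_m}\,\delta_{j,m}$. Since all $k_j\ge1$,
\begin{equation}\label{Lm}
L_{j,n}\lesssim\theta^{3(n-m)/4}L_{j,m}\qquad(m\le n).
\end{equation}
Choose $j_0\in\mathcal J$ that minimizes $L_{j,n}$ for infinitely many $n$, and consider only those $n$. Then $k=k_{j_0}$ is the largest of the $k_j$. Write $a_m=a_{j_0,m}$.

\begin{lemma}\label{steer}
Let $\eta\in\R$ be small and $m_0$ large. There are data converging in $\mathcal X$ to those of $u$ whose solutions $u^n$ exist up to time $t_{n+1}$ and satisfy, for $-\frac12\le t\le-\frac\theta2$,
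\begin{align}
p^n_{j_0}(h_mt)&=a_m\big(t^k+O(|\eta|)+o_{m\to\infty}(1)\big)\qquad(m_0\le m\le n),\label{st1}\\
p^n_{j_0}(h_nt)&=a_n\big(t^k+i\eta+o_{n\to\infty}(1)\big).\label{st2}
\end{align}
The implicit constant does not depend on $\eta$, $m_0$ or $n$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} The linearized flow from the initial time to $t_{m_0}$ has dense range in $L^2$. Indeed, a field orthogonal to the range gives a solution of the adjoint equation that vanishes at the initial time. In reversed time this equation has the form $D_t\phi=\bar\mu(D_1^2+D_2^2)\phi+O(|\phi|)$, and the connection has bounded curvature. So the Dirichlet quotient $\mathsf N$ of $\phi$ satisfies $\mathsf N'\lesssim1+\mathsf N$, and the classical backward uniqueness argument gives $\phi\equiv0$.

At time $t_{m_0}$, consider the real span of the fields $\Psi_j$, $i\Psi_j$ and $\mathbf T$. On it, $\kappa$ is an isomorphism and $\Lambda\le\frac32|\kappa|$. By density there is a smooth family of data through those of $u$, with a small parameter $\mathsf e\in\R^{4|\mathcal J|}$, with the following property. Every nonzero directional derivative $\phi$ of the solutions $u^{\mathsf e}$ satisfies $0<\Lambda\le2C_1|\kappa|$ at time $t_{m_0}$.

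\textbf{Step 2.} Call a small $\mathsf e$ \emph{admissible} if $u^{\mathsf e}$ exists up to $t_{n+1}$ and the following holds for all $j\in\mathcal J$ and $m_0\le m\le n$. On the rescaled interval $[-1,-\frac\theta2]$, $u^{\mathsf e}$ satisfies $\mathrm H(3\delta_{j,m})$ with $v_{j,m}$, and $|p^{\mathsf e}_j-p_j|\le\la_j/2$.

For such $\mathsf e$, the slabs $m_0,\dots,n$ are regular for $u^{\mathsf e}$, with uniform constants. Here (R1) follows from Proposition \ref{step}, and (R2) is proved as in Proposition \ref{rates}. We keep the annuli $\mathcal A$ of $u$. By Proposition \ref{cone}, the map $\dot{\mathsf e}\mapsto\kappa(t_{n+1})$ is invertible, and on slab $m$
\begin{equation}\label{back}
\Lambda\lesssim\theta^{-(n-m)/4}|\kappa(t_{n+1})| .
\end{equation}

Define a path $\mathsf e(s)$, with $\mathsf e(0)=0$, by prescribing $\kappa(t_{n+1})$ for $\phi=\partial_su^{\mathsf e(s)}$. All components are zero except that, in the variables of slab $n$,
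\[
\langle\phi,\Psi_{j_0}\rangle=2\pi i\eta\,\ell_{j_0,n}\,a_n/\sqrt{h_n}.
\]
This is an ordinary differential equation with continuous right side, and $|\kappa(t_{n+1})|\sim|\eta|L_{j_0,n}$ in unscaled units. By \eqref{Lm}, \eqref{back} and the choice of $j_0$,
\begin{equation}\label{Lam}
\Lambda\lesssim|\eta|L_{j,m}\ \text{ on slab }m,\text{ for all }j\in\mathcal J,\qquad|\mathsf e'(s)|\le C(m_0)\,\theta^{n/2}.
\end{equation}

\textbf{Step 3.} We show that the path stays admissible for $0\le s\le1$. Admissibility is a closed condition, since the lower bound on $\la_j^{\mathsf e}$ prevents blow-up. For $t\le t_{m_0}$ it holds with room to spare, because $\mathsf e\to0$. For later times we improve its three bounds, in rescaled variables, using \eqref{Lam} on slabs $m-1$ and $m$.

First, by \eqref{dgrad},
\[
\Big|\frac d{ds}\|u^{\mathsf e}-V\|_{L^2(B_1)}^2\Big|\lesssim\delta\Lambda+|y|\int_{B_1}|u^{\mathsf e}-V||\nabla u^{\mathsf e}|\lesssim|\eta|\delta^2 .
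\]
So $\|u^{\mathsf e}-V\|_{L^2(B_1)}\le2\delta$. Second, $\|\phi\|_{L^2(B_1)}\lesssim\sqrt m\,\Lambda$. The argument of \eqref{motion}, in the variable $s$, gives $|\xi^{\mathsf e}|\lesssim\sqrt m\,\delta\ll\delta\ell$. Third, on slab $m$, (b) gives
\[
\int_0^s\langle\phi,\Psi\rangle\,ds'=\int_{\mathcal A}\frac{w^{\mathsf e}-w}{\bar z}=2\pi\big(\ell+O(\ln\ell)\big)(p^{\mathsf e}-p)+O(\delta).
\]
Hence $|p^{\mathsf e}-p|\lesssim(|\eta|+m^{-1/2})\la$. This closes the continuity argument, and proves \eqref{st1} for $u^n=u^{\mathsf e(1)}$.

The last display also gives \eqref{st2} at $t=-\theta/2$. On slab $n$, the solutions $u^n$ and $u$ share the same $F$. By (c), $p^n-p$ is therefore constant there up to $o(\la)$. This proves \eqref{st2}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We keep the coordinates of Lemma \ref{window}, and the $T_1$ and $\UU$ of Section \ref{s4}.

\textbf{Step 1: generic regularity.} The set $\GG$ is open by (F1). Suppose it misses a nonempty open set $\mathcal O\subset\UU$. The lifespan is bounded and lower semicontinuous on $\mathcal O$. By Baire's theorem, its points of continuity are dense there. Among them choose one with the fewest singular indices. Let $u$ be its solution, and shift its blow-up time to $0$.

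Apply Lemma \ref{steer} with a small $\eta\ne0$. By a further tiny perturbation, we may assume that the data of $u^n$ are also points of continuity. Their blow-up times $T_n$ tend to $0$. By \eqref{lamc}, their singular indices lie in $\mathcal J$ for large $n$. By minimality, $j_0$ is one of them.

Choose $t_n'\in(t_{n+1},T_n)$ so close to $T_n$ that $p^n_{j_0}(t_n')=o(a_n)$ and the run based at $t_n'$ has $M\ge n$. Let $m\le n$ be the largest index with $h_m\ge|t_n'|$. Then $m\to\infty$. Apply \eqref{poly} and \eqref{dom} at step $m-1$ of this run. On $[-\frac12,t_n'/h_m]$, which contains $[-\frac12,-\frac\theta2]$, the function $p^n_{j_0}(h_mt)/a_m$ is within $o(\|G\|)$ of a polynomial $G$ of degree at most $K$.
\begin{itemize}
\item If $m=n$, then \eqref{st2} gives $G=t^k+i\eta+o(1)$. So $|G|\ge|\eta|/2$ on $[-1,1]$.
\item If $m<n$, then $t_n'/h_m\in[\theta,1]$. By \eqref{st1}, $G=t^k+O(|\eta|)+o(1)$, so $|G|\ge\theta^k/2$ there.
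\end{itemize}
Both cases contradict $p^n_{j_0}(t_n')=o(a_n)$. This proves (i).

\textbf{Step 2: limits of smooth solutions.} Let data in $\GG$ converge to $\tilde u_0\in\UU$. By (F1), a subsequence of the solutions converges in $C_tL^2_{\rm loc}$ to a map $\bar u$ with bounded energy and $\bar u_t\in L^2_{t,x}$. It agrees with the classical solution during its lifespan. The times with $\mathcal J\ne\emptyset$ form a closed set by \eqref{lamc}, and each is isolated by Proposition \ref{rates}. So $\bar u$ is a smooth solution away from finitely many points. With its energy bound, it is therefore a weak solution.

At a singular point, \eqref{mono} gives the rate and the limit $(-1)^k$. The parameter $c(t)$ converges, because $c=v_m(0,0)+O(m^{-2})$ on slab $m$ and $v_m(0,0)$ converges. The convergence of the bubble now follows from \eqref{bub}. So does the statement on the energy, since $\nabla(\bar u-U)$ is bounded in $L^\nu$. Thus every such limit satisfies (iii).

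\textbf{Step 3: uniqueness of the limit.} Let $\bar u$ and $\bar u'$ be two limits with the same data. Let $t_*$ be the last time up to which they agree, and suppose $t_*<T_1$. They have the same set $\mathcal J$ at $t_*$. If it is empty, Lemma \ref{dist} and Gronwall's inequality give a contradiction.

Otherwise apply Proposition \ref{rates} to both. They have the same past. So they have the same centers and orders, $a_m'/a_m\to1$, $\delta_m'\sim\delta_m$, and $\|v_m'-v_m\|\lesssim\delta_m$. Hence Proposition \ref{stab} applies on every future slab $m\ge m_0$, for some $m_0$.

When we pass from slab $m$ to slab $m-1$, the constraint on $y$ does not change. The change of cut-offs alters $u^y$ by $O(m^{-2}|y|)$ in $L^2$. So $\Lambda$ changes by a factor $1+o(1)$ here too. At the start of slab $m$, in unscaled units, $\Lambda\lesssim\sqrt{h_m}$, because $\bar u_t,\bar u_t'\in L^2_{t,x}$ and $|\xi_j-\xi_j'|\lesssim\sqrt{h_m}$. For fixed $t\in(t_*,t_*+h_{m_0}/2]$ it follows that
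\[
\Lambda(t)\lesssim e^{o(m)}\theta^{m/2}\to0\qquad\text{as }m\to\infty .
\]
So $y=0$ and $\bar u(t)=\bar u'(t)$, a contradiction.

The limit thus depends only on $\tilde u_0$. Since $\GG$ is dense, a diagonal argument shows that $\tilde u_0\mapsto\bar u$ is continuous. This proves (ii) and (iii).

\textbf{Step 4: separation.} Apply Lemma \ref{steer} to the original solution, so that $k$ is odd. By (i), we may assume that the data of $u^n$ lie in $\GG$. Consider the run of $u^n$ for the index $j_0$, based at $0$, with final time $T_1$. By (ii), $\la^n_{j_0}(0)\to0$, so $M\ge m_0\ge m_1$ for large $n$.

For $m_0\le m\le\min\{M,n\}$, \eqref{poly}, \eqref{dom} and \eqref{st1} show that $G_m/a_m$ is as close to $t^k$ as we wish, if $\eta$ is small and $m_0$ is large. So $|G_m(0)|\le\theta\Delta_m$, and therefore $M>n$. By \eqref{poly}, $p^n_{j_0}(s)/p^n_{j_0}(-s)$ is then close to $-1$ for $h_n/2\le s\le h_{m_0}/2$. By \eqref{st2}, $G_n=a_n(t^k+i\eta+o(1))$.

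Let $\Theta(s)$ be the increment of $\arg p_{j_0}$ over $[-s,s]$. For $u^n$, $\Theta(h_n/2)$ is close to $-\pi\operatorname{sgn}\eta$. By continuity in $s$, so is $\Theta(h_{m_0}/2)$. Now $\Theta(h_{m_0}/2)$ is a continuous function on $\GG$. By (ii) and \eqref{mono}, near $u_0$ it is close to an odd multiple of $\pi$, so it does not vanish. It takes both signs in every neighborhood of $u_0$. This proves (iv). \qed

\subsection{Proof of Corollary \ref{cor}}
For data in $\GG$, the Struwe solution is the classical one up to $T_1$. As these data tend to $u_0$, it converges to $\bar u$. By (iii), for $t$ slightly larger than $T$, $\bar u(t)$ has energy close to $4\pi$ in a small ball around $x_j$. The Struwe solution from $u_0$ has small energy there, by \eqref{locen}. So the two differ.

The solutions of \cite{WZZ} satisfy \eqref{simple} by \cite[Corollary 1.1]{WZZ}. By \cite[Theorem 1]{WZZ}, their scales are comparable to $(T-t)/|\ln(T-t)|^2$, and their gradients are bounded by a multiple of the reciprocal. So \eqref{finite} holds, and $k=1$ at every point. \qed

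\end{document}
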